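\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newtheorem*{question}{Question}
\newtheorem*{lemma-repeat}{Lemma \ref{primesum}}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\vs}{\vspace{3mm}}
\newcommand{\mc}{\mathcal}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\ka}{\kappa}

\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the Sifting Limit of a Sieve of Large Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the sifting limit $\beta_\ka$ in dimension $\ka > 1$ is at least $2\ka-2\ka^{1/3}$. Together with Selberg's upper bound, this gives $\beta_\ka \sim 2\ka$ as $\ka \to \infty$. It improves upon the lower bound $(2/e-o(1))\ka$ of Brady.
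\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Let $\mc{A}$ be a set of $X$ integers, and let $\mc{A}_d$ denote the set of multiples of $d$ in $\mc{A}$. In many problems one has a good approximation
$$|\mc{A}_d| = g(d)X+r_d$$
for squarefree $d$ up to some level $D$, with $g$ multiplicative and $r_d$ small on average. The basic task of sieve theory is to deduce from this alone that some element of $\mc{A}$ has no prime factor below $z$.

\vs

For example, take $\mc{A}$ to consist of the products $(n+h_1)\cdots(n+h_\ka)$ with $n \le X$, for an admissible tuple $h_1,\dots,h_\ka$. Then $g(p) = \ka/p$ for all large primes $p$, and one can take $D = X^{1-\ep}$. The larger $z$ is allowed to be, the closer one comes to the prime tuples conjecture.

\vs

Throughout, $g$ is a multiplicative function on the squarefree integers with $0 \le g(p) < 1$. We say that $g$ has \textit{dimension} $\ka$ if
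\begin{equation}\label{dimension} \sum_{p < z} g(p)\log p = \ka\log z+O(1) \qquad (z \ge 2).\end{equation}
Write $\Pi = \prod_{p<z} p$ and $V = \prod_{p < z}(1-g(p))$. A \textit{lower bound sieve of level $D$} is a collection of real numbers $\lam = (\lam_d)_{d \mid \Pi}$, vanishing for $d > D$, such that
$$\sum_{d \mid n} \lam_d \le 1_{n=1} \qquad \text{for all } n \mid \Pi.$$
Its \textit{main term} is
$$M(\lam) := \sum_{d \mid \Pi} \lam_d g(d).$$
Such a sieve shows that at least $XM(\lam)-\sum_d |\lam_d r_d|$ elements of $\mc{A}$ are coprime to $\Pi$, so it is of use only when $M(\lam) > 0$.

\vs

The \textit{sifting limit} $\beta_\ka$ is the infimum of those $s$ such that, for every $g$ of dimension $\ka$ and all large $z$, there is a lower bound sieve of level $z^s$ with $M(\lam) \gg V$. Some authors admit more functions $g$, or restrict the size of the $\lam_d$. Either change can only increase $\beta_\ka$, so our lower bound applies under those conventions too.

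\vs

It is known that $\beta_{1/2} = 1$ and $\beta_1 = 2$ (see \cite{iwaniec}, \cite{selberg}), but $\beta_\ka$ has not been determined for any $\ka > 1$. As $\ka \to \infty$, the Rosser--Iwaniec sieve \cite{iwaniec} gives $\beta_\ka \le (3.59\ldots+o(1))\ka$. The sieves of Ankeny and Onishi \cite{ao} and of Diamond, Halberstam, and Richert (see \cite{dh}) give $\beta_\ka \le (2.44\ldots+o(1))\ka$. Selberg \cite{selberg} proved with his $\Lambda^2\Lambda^-$ sieve that
\begin{equation}\label{selbergbound} \beta_\ka \le 2\ka+\frac{19}{36}+o(1) \qquad (\ka \to \infty);\end{equation}
see also \cite{franze} and \cite[Chapter 7]{fi}. The following problem goes back to the same work.

\vspace{1.5mm}

\begin{question}
How does $\beta_\ka$ grow with $\ka$? In particular, is the coefficient $2$ in \eqref{selbergbound} best possible?
\end{question}

\vspace{1.5mm}

Selberg showed that $\beta_\ka \ge (1/e-o(1))\ka$. Brady \cite{brady} doubled this to $(2/e-o(1))\ka$, which is the best previous lower bound known to us. We show that the coefficient $2$ is correct.

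\vspace{2mm}

\begin{theorem}\label{main}
Let $g$ have dimension $\ka > 1$, and let $z$ be sufficiently large in terms of $g$. Then every lower bound sieve $\lam$ of level $z^{2\ka-2\ka^{1/3}}$ has $M(\lam) \le 0$. Consequently $\beta_\ka \ge 2\ka-2\ka^{1/3}$, and
$$\lim_{\ka \to \infty} \frac{\beta_\ka}{\ka} = 2.$$
\end{theorem}

\vspace{1.5mm}

The obstruction is realized by sets of integers, so it applies to any argument that uses only the counts $|\mc{A}_d|$.

\vspace{1.5mm}

\begin{theorem}\label{sets}
Let $g$ and $z$ be as in Theorem \ref{main}, and let $1 \le D \le z^{2\ka-2\ka^{1/3}}$. For every positive integer $X$ there is a set $\mc{A}$ of $X$ positive integers, each having a prime factor below $z$, such that
$$\sum_{d \mid \Pi, \ d \le D} \big| |\mc{A}_d|-g(d)X \big| \ll_g (XD)^{1/2}(\log z)^{\ka/2}.$$
\end{theorem}

\vspace{1.5mm}

When $D = z^s$ with $s > 0$ fixed and $X = \lceil D^{1+\ep}\rceil$, the right side is smaller than $X$ by a power of $X$.

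\vs

The earlier lower bounds for $\beta_\ka$ came from Selberg's \textit{model problem}, in which all the sifting primes have the same size. Let $v_R$ be the supremum of those $v > 0$ for which some real polynomial $F$ of degree at most $R$ satisfies
\begin{equation}\label{model} F(0) = 1, \qquad F(k) \le 0 \text{ for } k = 1,2,\dots, \qquad \sum_{k \ge 0} F(k)\frac{v^k}{k!} > 0.\end{equation}
Brady \cite{brady} proved that $R/2+cR^{1/3} \le v_R \le R/2+O(R^{1/2})$ for large odd $R$, with an absolute constant $c > 0$. Our method shows that his lower bound has the right exponent.

\vspace{1.5mm}

\begin{theorem}\label{modeltheorem}
If $v \ge 1$ and a real polynomial $F$ of degree at most $R$ satisfies \eqref{model}, then $R > 2v-3v^{1/3}$. In particular, $v_R \le R/2+O(R^{1/3})$.
\end{theorem}

\vspace{1.5mm}

For $\beta_\ka$ itself we do not determine the second-order term. For large $\ka$, the difference $\beta_\ka-2\ka$ is now confined between $-2\ka^{1/3}$ and $\frac{19}{36}+o(1)$.

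\vs

\section{Motivation and Proof Sketch of Theorem \ref{main}}\label{motivation}

This section is informal, and the proofs do not depend on it.

\vs

A sieve asks when a limited supply of correlations forces an empty event to occur. In the model problem, \eqref{model} certifies that a point process whose correlations are Poisson up to order $R$ sometimes leaves a given interval of length $v$ empty. Aistleitner, Blomer, and Radziwi\l\l\ \cite{abr} studied which gaps are forced in a sequence by Poisson correlations of orders $2$ and $3$. Our strategy has a parallel in the work of Altman and Chase \cite{ac} on the case of order $2$.

\vs

Their argument has two steps. First, if the largest gap is nearly as small as an averaging argument allows, then there is almost no room for error. As a result, certain dense blocks of the sequence must by themselves reproduce a flat distribution of differences. Second, the differences within a block are biased towards $0$, so they cannot be flat. One can view this bias as a consequence of the difference measure of a finite set being positive definite. Our argument for sieve weights has two analogous steps.

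\vs

For the first step, suppose that $\lam$ is a lower bound sieve with $\lam_1 = 1$ and $M(\lam) > 0$. All the errors made by the sieve have the same sign, so their total size is less than $V$. This leaves so little room that the errors remain under control when each prime is given an arbitrary phase. It follows that the Dirichlet polynomial
$$P(w) = \sum_{d \le D} \mu(d)\lam_d g(d)d^{-w} \quad \text{must imitate} \quad E(w) = \prod_{p < z}\big(1+g(p)p^{-w}\big)$$
throughout the half-plane $\re w \ge 0$, in the sense that $|P/E-1| < 1$ there. By \eqref{dimension}, the frequencies of $-E'/E \approx \sum_{p<z} g(p)(\log p)p^{-w}$ are spread flatly over $[0,\log z]$, with density $\ka$.

\vs

For the second step, note that $P$ has no zeros in the half-plane. Write formally $-P'/P = \sum_n b_n n^{-w}$. We will see that the absence of zeros makes
$$\nu := (\log D)\delta_0-\sum_n b_n\big(\delta_{\log n}+\delta_{-\log n}\big)$$
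positive definite. So $\nu$ is biased towards $0$: its atom there has to outweigh the negative mass elsewhere. If $P$ were exactly $E$, that negative mass would be flat on $[-\log z,\log z]$ with density $\ka$, and we would get $\log D \ge 2\ka\log z$.

\vs

In reality we know only that the arguments of $P$ and $E$ differ by less than $\pi/2$. We therefore average the Fourier transform of $\nu$ over $[0,\tau/\log z]$ instead of evaluating it at $0$. In the bound for $\log D/\log z$, the uncertainty in the argument costs $\pi/\tau$ and the averaging costs $\ka\tau^2/9$. These balance when $\tau \asymp \ka^{-1/3}$.

\vs

\section{Proof of Theorem \ref{main}}\label{proofofmaintheorem}

Fix $g$, $z$, and $D \ge 1$. Let $\lam = (\lam_d)_{d \mid \Pi}$ be any real numbers vanishing for $d > D$. In this section $d$ and $n$ range over the divisors of $\Pi$, and $p$ ranges over the primes below $z$. We write $\arg$ for the principal value of the argument.

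\begin{definition}
Put $\theta(n) := \sum_{d \mid n} \lam_d$, and
$$\err(\lam) := \sum_{n > 1} |\theta(n)|\prod_{p \mid n}\frac{g(p)}{1-g(p)}.$$
For complex $w$, put
$$P(w) := \sum_d \mu(d)\lam_d g(d)d^{-w}, \qquad E(w) := \prod_p \big(1+g(p)p^{-w}\big).$$
\end{definition}

\vspace{1mm}

For any complex numbers $x_p$, we have the identity
\begin{equation}\label{identity} \sum_d \lam_d \prod_{p \mid d} x_p = \sum_n \theta(n)\prod_{p \mid n} x_p \prod_{p \nmid n} (1-x_p).\end{equation}
Indeed, the coefficient of $\lam_d$ on the right is $\prod_{p \mid d} x_p \prod_{p \nmid d}\big(x_p+(1-x_p)\big)$.

\vs

We first record how little error a useful sieve can make.

\vspace{1.5mm}

\begin{proposition}\label{smallerror}
If $\theta(n) \le 0$ for all $n > 1$ and $M(\lam) > 0$, then $\err(\lam) < \lam_1$.
\end{proposition}

\begin{proof}
Take $x_p = g(p)$ in \eqref{identity}. Since $\theta(1) = \lam_1$, we get
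\begin{equation}\label{mainterm} M(\lam) = V\Big(\lam_1+\sum_{n > 1}\theta(n)\prod_{p \mid n}\frac{g(p)}{1-g(p)}\Big).\end{equation}
Under the sign hypothesis, the right side equals $V(\lam_1-\err(\lam))$.
\end{proof}

\vs

The same quantity controls $P/E$ on a whole half-plane.

\vspace{1.5mm}

\begin{proposition}\label{imitation}
For $\re w \ge 0$, we have $|E(w)| \ge V$ and
$$\Big|\frac{P(w)}{E(w)}-\lam_1\Big| \le \err(\lam).$$
\end{proposition}

\begin{proof}
Take $x_p = -g(p)p^{-w}$. Then $|x_p| \le g(p)$, so $|1-x_p| \ge 1-g(p)$, which gives the first claim. The left side of \eqref{identity} is $P(w)$. Dividing by $\prod_p(1-x_p) = E(w)$ gives
$$\frac{P(w)}{E(w)} = \lam_1+\sum_{n > 1}\theta(n)\prod_{p \mid n}\frac{x_p}{1-x_p}.$$
The second claim follows, since $|x_p/(1-x_p)| \le g(p)/(1-g(p))$.
\end{proof}

\vs

Next we state the bias towards $0$ in the form that we will use. The proof is given in Section \ref{biassection}.

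\vspace{1.5mm}

\begin{proposition}\label{bias}
Let $Q(w) = \sum_{1 \le m \le D} a_m m^{-w}$ be a Dirichlet polynomial with $\inf_{\re w \ge 0}|Q(w)| > 0$. Then for every real $u$,
$$\re \frac{Q'}{Q}(iu) \ge -\frac{1}{2}\log D.$$
\end{proposition}

\vspace{1.5mm}

Together, the last two propositions give an inequality that holds for every $g$ and $z$, with no assumption on the dimension.

\vspace{1.5mm}

\begin{proposition}\label{phase}
If $\err(\lam) < \lam_1$, then for every $t > 0$,
$$\sum_{p < z} \arg\big(1+g(p)p^{it}\big) < \frac{\pi}{2}+\frac{t}{2}\log D.$$
\end{proposition}

\begin{proof}
Let $\Phi = P/E$. By Proposition \ref{imitation}, for $\re w \ge 0$ we have
$$\re \Phi(w) \ge \lam_1-\err(\lam) > 0 \quad \text{and} \quad |P(w)| \ge (\lam_1-\err(\lam))V.$$
The second inequality shows that Proposition \ref{bias} applies to $P$. The first shows that $\arg \Phi(iu)$ is a smooth function of $u$ with values in $(-\frac{\pi}{2},\frac{\pi}{2})$. This function vanishes at $u = 0$, because $\Phi(0)$ is real, and its derivative is $\re (\Phi'/\Phi)(iu)$. Hence
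\begin{equation}\label{winding} \frac{\pi}{2} > \arg \Phi(it) = \int_0^t \re\frac{P'}{P}(iu)\,du-\int_0^t \re\frac{E'}{E}(iu)\,du.\end{equation}
The first integral is at least $-\frac{t}{2}\log D$, by Proposition \ref{bias}. Each factor of $E(iu)$ has positive real part and is real at $u=0$, so
$$\int_0^t \re\frac{E'}{E}(iu)\,du = \sum_{p<z} \arg\big(1+g(p)p^{-it}\big) = -\sum_{p<z} \arg\big(1+g(p)p^{it}\big).$$
Substituting into \eqref{winding} completes the proof.
\end{proof}

\vs

The dimension enters only through the following estimate, whose routine proof is in the appendix.

\vspace{1.5mm}

\begin{lemma}\label{primesum}
If $g$ has dimension $\ka$ and $0 < \tau \le \pi$, then
$$\liminf_{z \to \infty} \sum_{p < z} \arg\big(1+g(p)p^{i\tau/\log z}\big) \ge \ka\int_0^\tau \frac{\sin x}{x}\,dx \ge \ka\Big(\tau-\frac{\tau^3}{18}\Big).$$
\end{lemma}

\vspace{1.5mm}

\begin{proof}[Proof of Theorem \ref{main}]
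Let $s = 2\ka-2\ka^{1/3}$, which is positive. We claim that if $z$ is large enough in terms of $g$, then
\begin{equation}\label{largeerror} \err(\lam) \ge \lam_1 \quad \text{for all real weights $\lam$ of level } z^s.\end{equation}
Suppose that \eqref{largeerror} fails for arbitrarily large $z$. Put $\tau = \frac{5}{2}\ka^{-1/3}$, so that $0 < \tau < \pi$. Apply Proposition \ref{phase} with $D = z^s$ and $t = \tau/\log z$, and let $z \to \infty$ through the values at which \eqref{largeerror} fails. By Lemma \ref{primesum},
$$\ka\Big(\tau-\frac{\tau^3}{18}\Big) \le \frac{\pi}{2}+\frac{s\tau}{2}.$$
Therefore
$$s \ge 2\ka-\frac{\ka\tau^2}{9}-\frac{\pi}{\tau} = 2\ka-\Big(\frac{25}{36}+\frac{2\pi}{5}\Big)\ka^{1/3}.$$
This contradicts the definition of $s$, since $\frac{25}{36}+\frac{2\pi}{5} < 1.96$. So \eqref{largeerror} holds.

\vs

By \eqref{largeerror} and Proposition \ref{smallerror}, no lower bound sieve of level $z^s$ has a positive main term. This covers all smaller levels as well. Functions of dimension $\ka$ exist, for instance $g(p) = \ka/(p+\ka)$, so $\beta_\ka \ge s$. Combining this with Selberg's bound \eqref{selbergbound} gives $\beta_\ka/\ka \to 2$.
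\end{proof}

\vspace{1mm}

\begin{remark}
The bound \eqref{largeerror} also constrains upper bound sieves, for which $\lam_1 \ge 1$ and $\theta(n) \ge 0$ for all $n$. For these, \eqref{mainterm} reads $M(\lam) = V(\lam_1+\err(\lam))$. Hence, for large $z$, every upper bound sieve of level $z^{2\ka-2\ka^{1/3}}$ has $M(\lam) \ge 2V$.
\end{remark}

\vs

\section{The bias near $0$, and a proof of Proposition \ref{bias}}\label{biassection}

Three examples show what Proposition \ref{bias} does and does not say. Let $0 < a < 1$ and $D = 2^R$, and consider
$$Q_1 = (1+a2^{-w})^R, \qquad Q_2 = (a+2^{-w})^R, \qquad Q_3 = (1-a2^{-w})^R.$$
The values of $Q_j'/Q_j$ at $w = 0$ are, respectively,
$$-\frac{a}{1+a}\log D, \qquad -\frac{1}{1+a}\log D, \qquad \frac{a}{1-a}\log D.$$

\vs

Letting $a \to 1$ in $Q_1$ shows that the constant $\frac{1}{2}$ is sharp. The polynomial $Q_2$ has zeros in the right half-plane, and for small $a$ its argument turns almost twice as fast as the proposition permits. So it is the absence of zeros that produces the coefficient $2$ in Theorem \ref{main}.

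\vs

Finally, $Q_3$ shows that there is no bound in the opposite direction. This explains the factor $\mu(d)$ in the definition of $P$. Without it, the Euler product would turn in the direction that the proposition leaves unrestricted.

\vs

The proof compares $Q$ with its reflection.

\begin{proof}[Proof of Proposition \ref{bias}]
Define
$$Q^*(w) := D^{-w}\,\overline{Q(-\overline{w})} = \sum_{1 \le m \le D} \overline{a_m}\,(D/m)^{-w}.$$
Since $D/m \ge 1$, the function $Q^*$ is bounded on $\re w \ge 0$. Also $|Q^*(iu)| = |Q(iu)|$ for real $u$. Thus $B := Q^*/Q$ is analytic and bounded on the closed half-plane $\re w \ge 0$, and has modulus $1$ on its boundary. By the Phragm\'en--Lindel\"of principle, $|B| \le 1$ on the whole half-plane.

\vs

Fix a real $u$. The function $\sigma \mapsto \log|B(\sigma+iu)|$ is smooth near $0$, vanishes at $0$, and is nonpositive for $\sigma > 0$. Its derivative at $0$ is therefore nonpositive, that is,
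$$\re \frac{(Q^*)'}{Q^*}(iu) \le \re\frac{Q'}{Q}(iu).$$
On the other hand, differentiating the definition of $Q^*$ gives
$$\frac{(Q^*)'}{Q^*}(iu) = -\log D-\overline{\frac{Q'}{Q}(iu)}.$$
Taking real parts and combining the two displays gives $2\re (Q'/Q)(iu) \ge -\log D$.
\end{proof}

\vs

\section{Proofs of Theorems \ref{sets} and \ref{modeltheorem}}\label{consequences}

For Theorem \ref{sets}, we pass to the dual linear program and then sample from its solution.

\begin{proof}[Proof of Theorem \ref{sets}]
We first find numbers $\alpha_n \ge 0$, indexed by the divisors $n > 1$ of $\Pi$, such that
\begin{equation}\label{dual} \sum_{n \,:\, d \mid n} \alpha_n = g(d) \qquad \text{for all } d \mid \Pi \text{ with } d \le D.\end{equation}
Suppose that there are none. By Farkas' lemma, there are real weights $\lam$ of level $D$ with $\theta(n) \le 0$ for all $n > 1$ and $M(\lam) > 0$. Proposition \ref{smallerror} gives $\lam_1 > 0$. Then $\lam/\lam_1$ is a lower bound sieve with positive main term, contrary to Theorem \ref{main}.

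\vs

The case $d = 1$ of \eqref{dual} says that $(\alpha_n)$ is a probability distribution. Draw $n_1,\dots,n_X$ independently from it, and set
$$\mc{A} = \{n_j(1+j\Pi) : 1 \le j \le X\}.$$
The greatest common divisor of $n_j(1+j\Pi)$ and $\Pi$ is $n_j$. So the $X$ listed integers are distinct, and each has a prime factor below $z$.

\vs

For $d \mid \Pi$ with $d \le D$, the count $|\mc{A}_d|$ is binomial with parameters $X$ and $g(d)$, by \eqref{dual}. Its variance is at most $Xg(d)$. By Cauchy--Schwarz,
$$\mathbb{E}\sum_{d \mid \Pi, \ d \le D} \big||\mc{A}_d|-g(d)X\big| \le \sum_{d \mid \Pi, \ d \le D} (Xg(d))^{1/2} \le \Big(XD\prod_{p<z}(1+g(p))\Big)^{1/2}.$$
Partial summation in \eqref{dimension} gives $\sum_{p<z} g(p) = \ka\log\log z+O(1)$, so the product is $O((\log z)^\ka)$. Some outcome of the sampling therefore satisfies the required bound.
\end{proof}

\vs

For the model problem, an exponential takes the place of the Euler product.

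\begin{proof}[Proof of Theorem \ref{modeltheorem}]
Let $\Psi(y) = \sum_{k \ge 0} F(k)(vy)^k/k!$. By \eqref{model},
$$q := \sum_{k \ge 1}|F(k)|\frac{v^k}{k!} < 1,$$
and so $|\Psi(y)-1| \le q$ for $|y| \le 1$.

\vs

We have $\sum_{k} k(k-1)\cdots(k-j+1)(vy)^k/k! = (vy)^je^{vy}$ for every $j \ge 0$. Hence $f(y) := e^{-vy}\Psi(y)$ is a real polynomial of degree at most $R$, and $|f(y)| \ge e^{-v}(1-q)$ for $|y| \le 1$. Proposition \ref{bias} therefore applies to $Q(w) := f(-2^{-w})$, with $D = 2^R$.

\vs

Put $\Phi(w) := \Psi(-2^{-w}) = \exp(-v2^{-w})Q(w)$. This function has positive real part on $\re w \ge 0$, and it is real at $w = 0$. Let $\tau > 0$ and $t = \tau/\log 2$. As in \eqref{winding},
$$\frac{\pi}{2} > \arg\Phi(it) = v\sin\tau+\int_0^t \re\frac{Q'}{Q}(iu)\,du \ge v\Big(\tau-\frac{\tau^3}{6}\Big)-\frac{R\tau}{2}.$$
Thus $R > 2v-v\tau^2/3-\pi/\tau$. Take $\tau = \frac{3}{2}v^{-1/3}$, and note that $\frac{3}{4}+\frac{2\pi}{3} < 3$. This gives $R > 2v-3v^{1/3}$. In particular $v = O(R)$ for $R \ge 1$, and the bound on $v_R$ follows.
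\end{proof}

\vs

\section{Appendix: Proof of Lemma \ref{primesum}}\label{appendix}

The statement to be proved is the following.

\vspace{1mm}

\begin{lemma-repeat}
If $g$ has dimension $\ka$ and $0 < \tau \le \pi$, then
$$\liminf_{z \to \infty} \sum_{p < z} \arg\big(1+g(p)p^{i\tau/\log z}\big) \ge \ka\int_0^\tau \frac{\sin x}{x}\,dx \ge \ka\Big(\tau-\frac{\tau^3}{18}\Big).$$
\end{lemma-repeat}

\begin{proof}
For $0 \le a < 1$ and $0 \le \phi \le \pi$, we have
$$\arg(1+ae^{i\phi}) = \int_0^a \im\frac{e^{i\phi}}{1+re^{i\phi}}\,dr = \int_0^a \frac{\sin\phi}{|1+re^{i\phi}|^2}\,dr \ge \int_0^a \frac{\sin\phi}{(1+r)^2}\,dr = \frac{a\sin\phi}{1+a}.$$
Let $m_z$ be the measure on $[0,1]$ which, for each $p < z$, places mass
$$\frac{g(p)}{1+g(p)}\cdot\frac{\log p}{\log z}$$
at the point $\log p/\log z$. Applying the inequality above with $a = g(p)$ and $\phi = \tau\log p/\log z$ gives
\begin{equation}\label{tointegral} \sum_{p < z} \arg\big(1+g(p)p^{i\tau/\log z}\big) \ge \int_0^1 \frac{\sin \tau x}{x}\,dm_z(x).\end{equation}

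\vs

Comparing \eqref{dimension} at $p$ and at $p+1$ shows that $g(p)\log p = O(1)$, so $g(p) \to 0$. Using \eqref{dimension} again, we obtain
$$\sum_{p < y}\frac{g(p)\log p}{1+g(p)} = (\ka+o(1))\log y \qquad (y \to \infty).$$
Taking $y = z^x$ shows that $m_z([0,x)) \to \ka x$ for each $x \in (0,1]$. Since $m_z$ has no mass at $1$, it converges weakly to $\ka$ times Lebesgue measure on $[0,1]$.

\vs

The integrand in \eqref{tointegral} extends continuously to $[0,1]$. So the right side of \eqref{tointegral} tends to
$$\ka\int_0^1 \frac{\sin\tau x}{x}\,dx = \ka\int_0^\tau \frac{\sin x}{x}\,dx.$$
The last inequality of the lemma follows from $\sin x \ge x-x^3/6$ for $x \ge 0$.
\end{proof}

\vs

\section{Acknowledgments}\label{acknowledgments}

The two-step strategy of Section \ref{motivation} resembles that of Altman and Chase \cite{ac}, although none of their statements is used in the proofs.

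\vs

Proposition \ref{bias} is classical. For ordinary polynomials it is the inequality underlying the Erd\H{o}s--Lax theorem \cite{lax}, and for entire functions it belongs to Hermite--Biehler theory \cite[Chapter VII]{levin}. A threshold of $\frac{1}{2}$ like the one in Theorem \ref{modeltheorem} occurs in the work of Pritsker and Varga \cite{pv} on approximation by exponentially weighted polynomials.

\vs

Testing a sieve against the sign $(-1)^{\omega(n)}$, where $\omega(n)$ is the number of prime factors of $n$, goes back to Selberg's parity examples. The duality between sieve weights and sifted sequences is also his \cite{selberg}.

\vs

\end{document}
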